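\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\PGL{{\rm PGL}}
\def\SL{{\rm SL}}
\def\Aut{{\rm Aut}}
\def\Sel{{\rm Sel}}
\def\diag{{\rm diag}}
\def\cF{{\mathcal F}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cX{{\mathcal X}}
\def\cB{{\mathcal B}}
\def\e{{\mathbf e}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{The average size of the $2$-Selmer group in a non-isotrivial one-parameter family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a nonzero integer $A$. We prove that the $2$-Selmer groups of the elliptic curves $y^2=x^3+Ax+t$, $t\in\Z$, have average size exactly $3$, so that the average rank is at most $1.5$. The result is uniform in $A$ and holds in short intervals. It rests on counting classes of integral binary quartic forms whose invariant $I$ has a prescribed nonzero value. The main difficulty is a uniformity estimate on this affine quadric. We obtain it by passing to a subgroup of bounded index in the Selmer group, whose elements are represented in lattices with controlled successive minima. As an application, we obtain non-isotrivial elliptic surfaces without $2$-torsion sections whose integer fibers of rank $0$ have positive upper density.
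\end{abstract}

\section{Introduction}
For integers $A$ and $t$ with $D(t):=4A^3+27t^2\neq0$, let $E_{A,t}$ be the elliptic curve
\[
y^2=g_t(x):=x^3+Ax+t.
\]
Values of $t$ with $D(t)=0$ are omitted from all sums. The heuristics of Poonen and Rains \cite{PR} predict that $2$-Selmer groups have average size $3$. Bhargava and Shankar \cite{BS} proved this when both coefficients vary and the curves are ordered by naive height.

Much less is known when a single integer parameter varies. Fouvry--Pomyka{\l}a \cite{FP}, Michel \cite{Mi} and Silverman \cite{Si} bounded the average rank in such families, assuming the Riemann hypothesis for the $L$-functions of the fibers and the Birch--Swinnerton-Dyer conjecture. Exact Selmer averages have been found in families of twists, where the $j$-invariant is constant; see Heath-Brown \cite{HB}, Smith \cite{Sm} and Alp\"oge--Bhargava--Shnidman \cite{ABS}. Koymans and Smith \cite{KS} conjecture the order of magnitude of the $\ell$-Selmer moments in an arbitrary family, and prove their conjecture when the Galois module $E[\ell]$ does not vary. To our knowledge, the value $3$ has not been established in any non-isotrivial family with one integer parameter.

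In this paper we establish it for the families $E_{A,t}$ with $A\ne0$ fixed. Here both the $j$-invariant and the module $E_{A,t}[2]$ vary with $t$.

\begin{theorem}\label{main}
Let $A$ be a nonzero integer. When the curves $E_{A,t}$, $t\in\Z$, are ordered by $|t|$, the average size of $\Sel_2(E_{A,t})$ is $3$.
\end{theorem}

In particular, the conjecture of \cite{KS} holds for the first moment of $\#\Sel_2$ in these families. The inequality $2r\le 2^r$ gives the following consequence.

\begin{cor}
For every nonzero integer $A$, the limsup of the average rank of the curves $E_{A,t}$, $|t|\le T$, is at most $1.5$.
\end{cor}

We may also let $A$ grow and confine $t$ to a short interval.

\begin{theorem}\label{uniform}
There is an absolute constant $\delta>0$ such that, as $T\to\infty$,
\[
\sum_{t\in\cI}\#\Sel_2(E_{A,t})=(3+o(1))\,|\cI|,
\]
uniformly over all integers $0<|A|\le T^{2/3}$ and all intervals $\cI\subset[-T,T]$ of length $|\cI|\ge T^{1-\delta}$.
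\end{theorem}

The region $|A|\le T^{2/3}$, $|t|\le T$ has the shape of the box used in \cite{BS}. Thus the average found there is already attained on each line $A=\text{constant}\neq0$. One may therefore restrict $A$ to any set of nonzero integers, such as the primes or the values of a polynomial.

Finally, we consider fibers of small rank. Caro and Pasten \cite{CP} pointed out that no non-isotrivial elliptic surface over $\Q$ was known to have infinitely many fibers whose rank equals the generic rank. Zywina \cite{Zy} gave the first example, by a descent at parameters built from primes in arithmetic progression. We obtain sets of positive upper density.

\begin{theorem}\label{small}
Let $A$ be a nonzero integer.
\begin{itemize}
\item[\textnormal{(a)}] Let $p,q\equiv1\pmod{24}$ be distinct primes not dividing $A$. For at least one $d\in\{1,p,q,pq\}$, the integers $t$ with $\Sel_2(E_{d^2A,t})=0$ have positive upper density.
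\item[\textnormal{(b)}] If $3A$ is not a square, then the integers $t$ with $E_{A,t}(\Q)[2]=0$ and $\#\Sel_2(E_{A,t})=2$ have positive lower density.
\end{itemize}
\end{theorem}

The curves in (a) have rank $0$. Our argument does not tell us which $d$ works. The curves in (b) have $2^\infty$-Selmer corank $1$, by the Cassels pairing. The main theorem of the preprint \cite{OAI} states that corank $1$ implies rank $1$. Granting it, a positive proportion of the curves $y^2=x^3+x+t$ have rank exactly $1$. We make no other use of that preprint.

\subsection{Methods of Proofs}
Nontrivial elements of $\Sel_2(E_{A,t})$ are represented by integral binary quartic forms with invariants $I=-48A$ and $J=-1728t$. We therefore count orbits on a level set of the quadratic form $I$. We combine Bhargava's averaging method with the circle method. This combination is due to Ruth \cite{Ru}, who treated the cone $I=0$, and it was developed by Alp\"oge \cite{Al} and in \cite{ABS}. Our evaluation of the singular series and integral through Haar measure also follows \cite{ABS}. This part of the argument leads to the upper bound $3$.

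To obtain equality, we must control the parameters that behave badly at a large prime. We say that $t$ is \emph{special} at a prime $p\geq5$ if some integer $r$ satisfies
\[
p^2\mid g_t(r)\quad\text{and}\quad p\mid g_t'(r).
\]
Equivalently, $\Z[x]/(g_t)$ is not maximal at $p$. Our main technical result is the following.

\begin{theorem}\label{tail}
For $0<|A|\le T^{2/3}$ and $3\le Y\le T^{1/10}$, we have
\[
\sum_{\substack{|t|\le T\\ t\textnormal{ special at some }p>Y}}\#\Sel_2(E_{A,t})\ll_\epsilon T^{1+\epsilon}\,Y^{-1/32}.
\]
\end{theorem}

The analogous estimate in \cite{ABS} uses the vanishing of the quadratic invariant to reduce to the geometric sieve of Browning and Heath-Brown \cite{BHB}. Our invariant does not vanish, and we argue differently. The Selmer elements that are trivial at $p$ form a subgroup of index at most $4$. If $t$ is special at $p$, each of them has a representative in one of at most $2(p+1)$ cosets of lattices of index $p^4$. We bound the number of points of the quadric in such a coset in terms of the shortest vector of the lattice. Counting on a quadric lattice by lattice is an idea used by Browning and Gorodnik \cite{BG} for power-free values. What makes it succeed here is that every vector $u$ of our lattices has $p\mid I(u)$ and $p^2\mid J(u)$. Short vectors must then lie on the cubic $J=0$, which has few points. This treats $p\le T^{7/15}$. For larger $p$ there are few special $t$, and a pointwise bound for class groups from \cite{BSTTTZ} suffices.

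Section \ref{sec2} states the orbit count and reduces it to a smooth sum over the quadric. That sum is evaluated in Section \ref{sec3}. In Section \ref{sec4} we compute the volumes and finish the count. Section \ref{sec5} contains the proofs of the theorems above.

\section{Counting classes of quartic forms with a fixed invariant}\label{sec2}
Let $V$ be the space of binary quartic forms
\[
f(x,y)=ax^4+bx^3y+cx^2y^2+dxy^3+ey^4.
\]
For any form or vector, $|\cdot|$ denotes the largest absolute value of a coefficient. The group $G=\PGL_2$ acts by $\gamma f(x,y)=f((x,y)\gamma)/\det(\gamma)^2$, with invariants
\[
I=12ae-3bd+c^2,\qquad J=72ace+9bcd-27ad^2-27b^2e-2c^3,
\]
and discriminant $\Delta=(4I^3-J^2)/27$. Put $\Gamma=G(\Z)$. A form is \emph{soluble} over a field if $z^2=f(x,y)$ has a solution there with $(x,y)\ne(0,0)$. An integral form is \emph{rootless} if it has no zero in $\PP^1(\Q)$.

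We recall the real orbits from \cite[\S2]{BS}. Above a pair $(I,J)$ with $\Delta<0$ there is one $G(\R)$-orbit. It is soluble and has stabilizer of order $2$. When $\Delta>0$ there are three orbits, two of them soluble, and each has stabilizer of order $4$. Orbits with bounded invariants have bounded representatives. We write $\chi$ for the indicator function of the $\R$-soluble forms.

Let $v$ be a place of $\Q$ and let $n\in\Q_v$. The quadric $\{f\neq0: I(f)=n\}$ carries the Gelfand--Leray measure $df/dI$, which is $da\,db\,dc\,dd/|12a|_v$ where $a\ne0$. We write $\sigma_v(W;n)$ for the integral of $W$ against it. By scaling, the part of the quadric with $|f|_v\le\rho$ has measure $O(\rho^3)$, uniformly in $n$. Hence $\sigma_v(W;n)$ is continuous in $n$ when $W$ is continuous and compactly supported. It is the density of the push-forward of $W\,df$ under $I$.

From now on $\lambda$ is large, $n$ is an integer with $0<|n|\le48\lambda^2$, and $\iota=n/\lambda^2$. Also $\cJ$ is a subinterval of $[-1728,1728]$. Implied constants never depend on $n$ or $\cJ$, and $C$ denotes an absolute constant that may change from line to line. Put
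\[
\cX=\{f\in V_\Z: f\text{ is rootless},\ I(f)=n,\ \Delta(f)\ne0\}.
\]
A \emph{weight modulo $m$} is a product $\psi=\prod_p\psi_p$ of $G(\Z_p)$-invariant functions $\psi_p:V_{\Z_p}\to[0,1]$ that are periodic modulo $m$, with $\psi_p=1$ for $p\nmid m$. For any $\Gamma$-invariant function $\psi$ on $\cX$, define
\[
N(\psi)=\sum_{\substack{f\in\Gamma\backslash\cX\\ J(f)\in\lambda^3\cJ}}\frac{\chi(f)\psi(f)}{\#\Aut_\Z(f)},
\]
where $\Aut_\Z(f)$ is the stabilizer of $f$ in $\Gamma$. It has order at most $4$.

\begin{theorem}\label{count}
There is an absolute constant $0<\eta<1/10$ such that, for every weight $\psi$ modulo $m\le\lambda^\eta$,
\[
N(\psi)=\frac{\zeta(2)}{27}\,\lambda^3|\cJ|\prod_p\sigma_p(\psi_p;n)+O(\lambda^{3-\eta}).
\]
\end{theorem}

\subsection{Smooth weights for the averaging}
We use the Haar measure $dg$ of \cite{BS}, for which $\Gamma\backslash G(\R)$ has volume $2\zeta(2)$. Gauss's fundamental domain $\cF$ consists of elements
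\[
g=\begin{pmatrix}1&0\\u&1\end{pmatrix}\diag(s^{-1},s)\,k,\qquad |u|\le\tfrac12,\quad s\gg1,\quad k\in{\rm SO}_2(\R),
\]
and $dg$ is a constant multiple of $s^{-2}\,du\,d^\times s\,dk$. For $W\in C_c^\infty(V_\R)$ and $\Delta(f)\neq0$, put
\[
W^\natural(f)=\int_{G(\R)}W(g^{-1}f)\,dg.
\]
For $W\geq0$ and any $\Gamma$-invariant $\psi\geq0$, unfolding gives the smooth form of the averaging method (compare \cite{BSS}):
\begin{equation}\label{unfold}
\sum_{f\in\Gamma\backslash\cX}\frac{\psi(f)W^\natural(f/\lambda)}{\#\Aut_\Z(f)}=\int_{\cF}\sum_{f\in\cX}\psi(f)W(g^{-1}f/\lambda)\,dg.
\end{equation}
Fix a nonnegative $\Phi\in C_c^\infty(V_\R)$ such that $\Phi^\natural(f)\ge1$ whenever $\Delta(f)\ne0$ and $|I(f)|,|J(f)|\le2000$. Let $\cB$ be its support.

Let $\kappa>0$ be smaller than a suitable absolute constant. Let $\mathcal Z$ consist of $0$, the endpoints of $\cJ$, and the real solutions of $j^2=4\iota^3$. Choose smooth functions $\omega,\omega^+:\R\to[0,1]$, with $i$-th derivatives $O_i(\kappa^{-i})$, as follows. The function $\omega$ is at most $1_\cJ$, vanishes within $\kappa$ of $\mathcal Z$, and equals $1_\cJ$ at distance more than $2\kappa$ from $\mathcal Z$. The function $\omega^+$ equals $1$ within $2\kappa$ of $\mathcal Z$ and vanishes at distance more than $3\kappa$. Fix a smooth $\theta:\R\to[0,1]$ supported in $[-1,1]$ with $\theta(0)=1$. Define
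\begin{equation}\label{Wdef}
W_0(f)=\frac{\Phi(f)}{\Phi^\natural(f)}\,\chi(f)\,\omega(J(f))\,\theta\Big(\frac{I(f)-\iota}{\kappa^3}\Big),\qquad W_+(f)=\Phi(f)\,\omega^+(J(f)),
\end{equation}
with $W_0=0$ where $\Delta=0$.

\begin{lemma}\label{smooth}
The functions $W_0$ and $W_+$ are smooth and bounded by $\Phi$, and their derivatives of order at most $9$ are $O(\kappa^{-C})$. If $I(f)=\iota$ and $\Delta(f)\ne0$, then
\[
\big|\chi(f)1_\cJ(J(f))-W_0^\natural(f)\big|\le W_+^\natural(f).
\]
\end{lemma}

\begin{proof}
For such $f$ we have $W_0^\natural=\chi\,\omega(J)$ and $W_+^\natural=\Phi^\natural\omega^+(J)$, which gives the inequality.

On the support of $W_0$ we have $|\Delta|\gg\kappa^2$ and $\Phi^\natural\geq1$, and $\chi$ is locally constant. It remains to bound the derivatives of $\Phi^\natural$ at a bounded $f$ with $|\Delta(f)|\gg\kappa^2$. Suppose $g^{-1}f\in\cB$, and write $g^{-1}=k_1\diag(s,s^{-1})k_2$ with $s\ge1$ and $k_1,k_2$ orthogonal. Then $k_2f$ has $a\ll s^{-4}$ and $b\ll s^{-2}$. Since $\Delta$ lies in the ideal $(a,b^2)$, we get $\Delta(f)\ll s^{-4}$. So only $s\ll\kappa^{-1/2}$ contributes to $\Phi^\natural$, and we may differentiate under the integral sign.
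\end{proof}

\subsection{Removing the cusp}
\begin{lemma}\label{cusp}
For $S\ge1$ we have
\[
\int_{g\in\cF,\ s>S}\#(\cX\cap\lambda g\cB)\,dg\ll_\epsilon\lambda^{3+\epsilon}S^{-2}.
\]
\end{lemma}

\begin{proof}
A form in $\lambda g\cB$ satisfies
\[
a\ll\lambda s^{-4},\quad b\ll\lambda s^{-2},\quad c\ll\lambda,\quad d\ll\lambda s^2,\quad e\ll\lambda s^4.
\]
If it is rootless, then $ae\ne0$, so $s\ll\lambda^{1/4}$. There are then $O(\lambda^3)$ choices for $(b,c,d)$. Each determines the nonzero integer $12ae=n+3bd-c^2\ll\lambda^2$, and so leaves $O(\lambda^\epsilon)$ choices for $(a,e)$. Now integrate against $s^{-2}d^\times s$.
\end{proof}

\subsection{Forms with a rational root}
We use the following standard form of the divisor bound. If $k_1,k_2,k_3$ are nonzero integers of absolute value at most $H$, then
\begin{equation}\label{conic}
\#\{(x,y)\in\Z^2:|x|,|y|\le H,\ k_1x^2+k_2y^2=k_3\}\ll_\epsilon H^\epsilon.
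\end{equation}
The next lemma is a weak form of \cite[Theorem 1.11]{BG}.

\begin{lemma}\label{quadric}
Let $Q\in\Z[x_1,\dots,x_4]$ be a quadratic polynomial with coefficients bounded by $H$, whose quadratic part has rank at least $3$. For $B\geq1$, it has $O_\epsilon((BH)^\epsilon B^2)$ integral zeros with $|x|\le B$.
\end{lemma}

\begin{proof}
Since $\SL_4(\Z)$ is Zariski dense in $\SL_4$, one of a fixed finite set of unimodular substitutions makes the leading principal minors of orders $1$, $2$ and $3$ nonzero. Completing squares turns $Q=0$ into
\[
y_1^2+ky_2^2=R(x_3,x_4).
\]
Here $k\ne0$, the coefficient of $x_3^2$ in $R$ is nonzero, and $y_1,y_2$ are integral affine forms that determine $(x_1,x_2)$ once $(x_3,x_4)$ is given. By \eqref{conic}, each pair $(x_3,x_4)$ with $R\ne0$ contributes $O((BH)^\epsilon)$. There are $O(B)$ pairs with $R=0$, and each contributes $O(B)$.
\end{proof}

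\begin{lemma}\label{reducible}
For $L\ge\lambda$, there are $O_\epsilon(L^{2+\epsilon})$ integral forms with $|f|\le L$ and $I(f)=n$ that have a rational root.
\end{lemma}

\begin{proof}
Write $f=\ell h$, where $\ell$ is a primitive linear form and $h$ is a nonzero integral cubic form. Then $|\ell||h|\ll L$. The quadratic form $h\mapsto I(\ell h)$ has rank $3$, as one sees by moving $\ell$ to $y$. By Lemma \ref{quadric}, the count is $\ll L^\epsilon\sum_{|\ell|\ll L}(L/|\ell|)^2\ll L^{2+2\epsilon}$.
\end{proof}

\section{Equidistribution of integral quartic forms on the quadric}\label{sec3}
The classical circle method is enough for our purposes. We give the argument because we need uniformity in $n$, in the modulus and in the smooth weight. Write $\e(x)=\exp(2\pi ix)$.

\begin{proposition}\label{circle}
Let $K\geq1$. Let $W$ be smooth and supported in $|f|\le K$, with all derivatives of order at most $9$ bounded by $K$. If $\psi$ is a weight modulo $m$, then
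\[
\sum_{\substack{f\in V_\Z\\ I(f)=n}}\psi(f)W(f/\lambda)=\lambda^3\sigma_\infty(W;\iota)\prod_p\sigma_p(\psi_p;n)+O\big((Km)^C\lambda^{5/2}\big).
\]
Moreover, $\sigma_p(1;n)=1+O(p^{-3/2})$.
\end{proposition}

\begin{proof}
Put $F(\tau,\xi)=\int W(x)\e(\tau I(x)-\xi\cdot x)\,dx$. We claim that
\begin{equation}\label{osc}
F(\tau,\xi)\ll K^C(1+|\tau|)^{-5/2}\Big(1+\frac{|\xi|}{1+|\tau|}\Big)^{-6}.
\end{equation}
Since $I$ is nondegenerate, the Fourier transform of $\e(\tau I)$ has absolute value $O(|\tau|^{-5/2})$. Hence $F\ll\min(\|W\|_1,|\tau|^{-5/2}\|\widehat W\|_1)$, which proves \eqref{osc} when $|\xi|\le CK(1+|\tau|)$. For larger $\xi$, one partial derivative of the phase has size $\asymp|\xi|$ throughout the support. Nine integrations by parts then give $F\ll K^C|\xi|^{-9}$, and the claim follows.

The sum in the proposition equals $\int_0^1\Theta(\alpha)\e(-n\alpha)\,d\alpha$, where
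\[
\Theta(\alpha)=\sum_{f\in V_\Z}\psi(f)W(f/\lambda)\e(\alpha I(f)).
\]
Take the Farey dissection of order $\lfloor\lambda\rfloor$, and write $\alpha=r/q+\tau/\lambda^2$ on the arc around $r/q$. This arc contains the range $|\tau|\le\lambda/(2q)$ and is contained in $|\tau|\le\lambda/q$. Poisson summation modulo $qm$ gives
\[
\Theta(\alpha)=\lambda^5\sum_{\xi\in\Z^5}\mathcal G(r,q,\xi)\,F\Big(\tau,\frac{\lambda\xi}{qm}\Big),
\]
where
\[
\mathcal G(r,q,\xi)=\frac1{(qm)^5}\sum_{f\bmod qm}\psi(f)\,\e\Big(\frac{rI(f)}q+\frac{\xi\cdot f}{qm}\Big)\ll m^5q^{-5/2}.
\]
The last bound is the usual estimate for quadratic Gauss sums, applied in each class modulo $m$. As $q(1+|\tau|)\le2\lambda$, the terms with $\xi\ne0$ contribute
\[
\ll(Km)^C\lambda^{5/2}\big(q(1+|\tau|)/\lambda\big)^{7/2}\ll(Km)^C\lambda^{5/2}
\]
to $\Theta(\alpha)$, by \eqref{osc}. The terms with $\xi=0$ contribute
\[
\lambda^3\sum_{q\le\lambda}\ \sum_{r\in(\Z/q\Z)^\times}\mathcal G(r,q,0)\,\e(-rn/q)\int_{\rm arc}F(\tau,0)\e(-\tau\iota)\,d\tau
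\]
to the integral. Extending each $\tau$-integral to $\R$ costs $\ll(Km)^C\lambda^3\sum_{q\le\lambda}q^{-3/2}(q/\lambda)^{3/2}$. Extending the sum to all $q$ costs $\ll(Km)^C\lambda^3\sum_{q>\lambda}q^{-3/2}$. Both errors are admissible.

By Fourier inversion over $\R$ and over each $\Z_p$, the completed integral is $\sigma_\infty(W;\iota)$ and the completed series is $\prod_p\sigma_p(\psi_p;n)$. When $m=1$, the terms with $q=p^j$ add up to $O(p^{-3j/2})$, which gives the last assertion.
\end{proof}

\section{Volume estimates}\label{sec4}
\subsection{The real volume}
\begin{lemma}\label{volume}
The functions in \eqref{Wdef} satisfy
\[
\sigma_\infty(W_0;\iota)=\frac{|\cJ|}{54}+O(\kappa),\qquad\sigma_\infty(W_+;\iota)\ll\kappa^{1/3}.
\]
\end{lemma}

\begin{proof}
The change of variables formula of \cite[\S2.4 and \S3.4]{BS} reads
\[
\int_{V_\R}W\,df=\frac1{27}\iint\sum_{f}\frac{W^\natural(f)}{\#\Aut_\R(f)}\,dI\,dJ,
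\]
where $f$ runs over the $G(\R)$-orbits with invariants $(I,J)$. For either sign of $\Delta$, the soluble orbits have $\sum1/\#\Aut_\R(f)=1/2$. Apply the formula to $W_0$ times an arbitrary test function of $I$. This gives $\sigma_\infty(W_0;\iota)=\frac1{54}\int\omega$, which is the first claim.

For the second, we bound the measure of the bounded forms on $I=\iota$ whose invariant $J$ lies in a given interval of length $6\kappa$. Fix $a\ne0$, $b$ and $c$, and eliminate $e$. Then
\begin{equation}\label{Jd}
J=-27ad^2+(\text{a polynomial of degree at most $1$ in $d$}).
\end{equation}
So $d$ lies in a set of measure $O((\kappa/|a|)^{1/2})$, and the region $|a|\ge\rho$ contributes $O((\kappa/\rho)^{1/2})$.

On the region $|a|<\rho$, use the coordinates $(a,b,c,e)$, in which the measure is $da\,db\,dc\,de/|3b|$. Since $d$ is bounded, $|b|\gg|12ae+c^2-\iota|$. The integral over $b$ is therefore $O(1+|\log|12ae+c^2-\iota||)$, and its integral over $c$ is $O(1)$. This region contributes $O(\rho)$. Take $\rho=\kappa^{1/3}$.
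\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Put $\kappa=\lambda^{-3\eta}$ and $S=\lambda^\eta$. By Lemma \ref{smooth}, $N(\psi)$ equals \eqref{unfold} with $W=W_0$, up to an error bounded by \eqref{unfold} with $W=W_+$. In both integrals, the region $s>S$ contributes $O(\lambda^{3-2\eta+\epsilon})$, by Lemma \ref{cusp}.

For $s\le S$, extend the inner sum to all integral $f$ with $I(f)=n$. For $W_+$ this only increases the sum. For $W_0$, which vanishes where $\Delta=0$, it adds $O((\lambda S^4)^{2+\epsilon})$, by Lemma \ref{reducible}.

Now apply Proposition \ref{circle} to $f\mapsto W(g^{-1}f)$, with $K\ll(S/\kappa)^C$. Its error term is $O(\lambda^{3-\eta})$ if $\eta$ is small enough. Its main term does not depend on $g$, because $g$ preserves $I$ and $df$. The region $s\le S$ has volume $2\zeta(2)+O(S^{-2})$, and $\prod_p\sigma_p(\psi_p;n)\ll1$. The theorem now follows from Lemma \ref{volume}.
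\end{proof}

\subsection{Densities of congruence conditions}
Let $r\in\PP^1(\F_p)$, and let $v\in\Z^2$ reduce to $r$. We say that $f\in V_{\Z_p}$ is \emph{weak at $(p,r)$} if $p^2\mid f(v)$ and both partial derivatives of $f$ vanish at $v$ modulo $p$. This does not depend on the choice of $v$. After a substitution in $\SL_2(\Z)$ we may take $v=(1,0)$, and the condition becomes
\[
p^2\mid a,\qquad p\mid b.
\]
We say that $f$ is \emph{weak at $p$} if it is weak at some $(p,r)$. Let $\beta_p$ be the indicator function of the forms that are weak at $p$ or are congruent modulo $p$ to a constant times a square. It is a weight modulo $p^2$.

\begin{lemma}\label{density}
\textnormal{(a)} For $p\ge5$, we have $\sigma_p(\beta_p;n)\ll p^{-2}$.

\textnormal{(b)} For fixed $p$, we have $\sigma_p(1_{p^k\mid\Delta};n)\to0$ as $k\to\infty$, uniformly in $n$.
\end{lemma}

\begin{proof}
(a) The forms divisible by $p$ contribute $O(p^{-3})$. Every other point of the quadric is smooth modulo $p$, so its class modulo $p^j$ has measure $p^{-4j}$.

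For a binary quadratic form $Q$ we have $I(zQ^2)=z^2{\rm disc}(Q)^2$. If $p\nmid n$, each $Q\in\PP^2(\F_p)$ allows at most two values of $z$. If $p\mid n$, there are $p+1$ choices of $Q$ and at most $p$ of $z$. In both cases we get $O(p^2)$ classes modulo $p$, of total measure $O(p^{-2})$.

A form weak at $(p,r)$ has, in suitable coordinates, $p^2\mid a$, $b=pb'$ and $c^2-3pb'd\equiv n\pmod{p^2}$. If $p\nmid n$, there are at most two values of $c$ modulo $p^2$ for each $(b',d)$. If $p\mid n$, then $p\mid c$ and $b'd$ is determined modulo $p$. In both cases there are $O(p^5)$ classes modulo $p^2$. Summing over $r$ gives measure $O(p^{-2})$.

(b) These functions of $n\in\Z_p$ are continuous, and they decrease with $k$ to the measure of the locus $\Delta=0$. That measure is zero by \eqref{Jd}. Dini's theorem gives the uniformity.
\end{proof}

\section{The average size of the $2$-Selmer groups of the fibers}\label{sec5}
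For a finite set $\Sigma$ of primes, let $\Sel_\Sigma(E)$ be the subgroup of $\Sel_2(E)$ whose elements are trivial in $H^1(\Q_p,E[2])$ for all $p\in\Sigma$. We prove the following refinement of Theorems \ref{main} and \ref{uniform}.

\begin{theorem}\label{general}
There is an absolute constant $\delta>0$ with the following property. Fix $m_0\ge1$, a class $t_0$ modulo $m_0$, and a set $\Sigma$ of prime divisors $p\ge5$ of $m_0$. Let $A$ and $\cI$ be as in Theorem \ref{uniform}, and suppose that $p\nmid D(t_0)$ for all $p\in\Sigma$. Then, uniformly in $A$ and $\cI$,
\[
\sum_{\substack{t\in\cI\\ t\equiv t_0\ (m_0)}}\big(\#\Sel_\Sigma(E_{A,t})-1\big)=\frac{2|\cI|}{m_0}\prod_{p\in\Sigma}\frac1{\#E_{A,t_0}(\F_p)[2]}+o(|\cI|).
\]
\end{theorem}

Throughout this section we put
\[
\lambda=T^{1/3},\qquad n=-48A,\qquad Z=\lambda^{7/5},\qquad E_t=E_{A,t}.
\]
A form \emph{belongs to $t$} if its invariants are $(-48A,-1728t)$. It then has $\Delta=-2^{12}D(t)$.

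We recall the parametrization of Birch and Swinnerton-Dyer, in the form given in \cite[\S3]{BS}. Over a field $k$ of characteristic zero, the $G(k)$-orbits of forms belonging to $t$ inject into $H^1(k,E_t[2])$, compatibly with field extension. Their stabilizers are isomorphic to $E_t(k)[2]$. The soluble orbits correspond to $E_t(k)/2E_t(k)$. The forms with a root in $\PP^1(k)$ make up the orbit of the zero class, which contains
\[
f_t=x^3y+16Axy^3+64ty^4.
\]
Finally, every element of $\Sel_2(E_t)$ is represented by an integral form belonging to $t$.

\subsection{The uniformity estimate}
\begin{lemma}\label{Jzero}
For $\mu\geq1$, there are $O_\epsilon(\mu^{3+\epsilon})$ integral forms with $|f|\le\mu$ and $J(f)=0$.
\end{lemma}

\begin{proof}
We have the identity
\[
9(8ac-3b^2)(8ce-3d^2)=(9bd-4c^2)^2+8cJ.
\]
If $c\ne0$ and $9bd\ne4c^2$, it leaves $O(\mu^\epsilon)$ pairs $(a,e)$ for each $(b,c,d)$. If $c\ne0$ and $9bd=4c^2$, there are $O(\mu^{1+\epsilon})$ triples $(b,c,d)$ and $O(\mu^2)$ pairs $(a,e)$. If $c=0$, the equation is $ad^2+b^2e=0$, which has $O(\mu^3)$ solutions.
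\end{proof}

\begin{proposition}\label{lattice}
Let $L\ge\lambda$ and $3\le P\le L^2$. The number of $f\in\cX$ with $|f|\le L$ that are weak at some prime $p\in(P,2P]$ is
\[
\ll_\epsilon L^\epsilon\big(L^3P^{-2/9}+L^2P^{2/3}+P^2\big).
\]
\end{proposition}

\begin{proof}
Fix $(p,r)$. In coordinates where $r=(1:0)$, let $\Lambda\subset V_\Z$ be the lattice
\[
p^2\mid a,\qquad p\mid b,\qquad p\mid c.
\]
It has index $p^4$ and contains $p^2V_\Z$. A form with $I=n$ that is weak at $(p,r)$ has $c^2\equiv n\pmod p$, so it lies in one of at most two cosets of $\Lambda$. From the formulas for the invariants,
\begin{equation}\label{divis}
p\mid I(u)\quad\text{and}\quad p^2\mid J(u)\qquad\text{for all }u\in\Lambda.
\end{equation}

Let $\mu_1\le\dots\le\mu_5\le p^2$ be the successive minima of $\Lambda$ for the norm $|\cdot|$ in the original coordinates. Their product is $\asymp p^4$. Choose a reduced basis $u_1,\dots,u_5$, so that $|\sum x_iu_i|\asymp\max_i|x_i|\mu_i$. If a coset contains a form $f_0$ with $|f_0|\le L$, then all such forms in it can be written as $f_0+\sum x_iu_i$ with
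\[
x_i\ll B_i:=1+L/\mu_i.
\]
Fix $x_5$. The restriction of $I$ to the span of $u_1,\dots,u_4$ has rank at least $3$, because $I$ has rank $5$. Cover the range of $(x_1,\dots,x_4)$ by $O(B_1B_2/B_3^2)$ cubes of side $B_3$, and apply Lemma \ref{quadric} in each. All the coefficients involved are $L^{O(1)}$. We find $O(L^\epsilon B_1B_2B_5)$ solutions of $I=n$ in the coset.

Since $\mu_5^3\gg p^4/(\mu_1\mu_2)$, we have $\mu_1\mu_2\mu_5\gg p^{4/3}(\mu_1\mu_2)^{2/3}\ge(p\mu_1)^{4/3}$. Hence the pair $(p,r)$ contributes
\begin{equation}\label{perpair}
\ll L^\epsilon\Big(1+\frac{L^2}{\mu_1^2}+\frac{L^3}{(P\mu_1)^{4/3}}\Big).
\end{equation}
There are $O(P^2)$ pairs $(p,r)$, so those with $\mu_1\ge p^{2/3}/6$ give an admissible total.

Divide the remaining pairs into dyadic ranges $\mu\le\mu_1<2\mu$, where $1\le\mu\ll P^{2/3}$. Let $u\in\Lambda$ have $|u|=\mu_1$. Then $|J(u)|\le137|u|^3<p^2$, so $J(u)=0$ by \eqref{divis}. Also $u$ is nonzero modulo $p$, and it has a root of multiplicity at least $3$ at $r$. Thus $u$ and $p$ determine $r$.

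\medskip\noindent\textbf{Case 1: $I(u)\ne0$.}
Here $p$ divides $I(u)$, so Lemma \ref{Jzero} leaves $O(\mu^{3+\epsilon})$ pairs $(p,r)$. By \eqref{perpair}, they contribute
\[
\ll L^\epsilon\big(\mu^3+L^2\mu+L^3P^{-4/3}\mu^{5/3}\big).
\]
This is admissible because $\mu\ll P^{2/3}$.

\medskip\noindent\textbf{Case 2: $I(u)=0$.}
Both invariants of $u$ vanish, so $u=\ell^3\ell'$ for integral linear forms $\ell,\ell'$, with $\ell$ primitive and $|\ell|\ll\mu^{1/3}$. A primitive zero $v\in\Z^2$ of $\ell$ reduces to $r$. Hence there are $O(P\mu^{2/3})$ pairs $(p,r)$.

Such a pair contributes only if some rootless $f$ with $|f|\le L$ is weak at it. Then $f(v)$ is a nonzero multiple of $p^2$, and so $P^2\ll L\mu^{4/3}$. By \eqref{perpair}, these pairs contribute
\[
\ll L^\epsilon\big(P\mu^{2/3}+L^2P\mu^{-4/3}+L^3P^{-1/3}\big)\ll L^\epsilon\big(P^2+L^3P^{-1/3}\big).\qedhere
\]
\end{proof}

\begin{cor}\label{weak}
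Let $3\le Y\le\lambda^{3/10}$. The number of $\Gamma$-orbits in $\cX$ with $|J|\le1728\lambda^3$ that are weak at some prime $p\in(Y,Z]$ is $O_\epsilon(\lambda^{3+\epsilon}Y^{-1/32})$.
\end{cor}

\begin{proof}
Apply \eqref{unfold} with $W=\Phi$, taking $\psi$ to be the indicator function of these orbits. For $s>S$ use Lemma \ref{cusp}. For $s\le S$ use Proposition \ref{lattice} with $L\asymp\lambda S^4$, summed over dyadic $P$. The result is
\[
\ll\lambda^{3+\epsilon}\big(S^{-2}+S^{12}(Y^{-2/9}+\lambda^{-1/15})\big).
\]
We have $\lambda^{-1/15}\le Y^{-2/9}$, so the choice $S=Y^{1/63}$ gives $O(\lambda^{3+\epsilon}Y^{-2/63})$.
\end{proof}

If $t$ is special at $p$, then $p^2\mid D(t)$. The converse holds when $p\nmid6A$, as one sees by taking $r\equiv-3t/(2A)\pmod{p^2}$. For every $p\geq5$, the special $t$ lie in at most two classes modulo $p^2$. Indeed, $3r^2+A\equiv0\pmod p$ has at most two solutions, and each determines $r^3+Ar$ modulo $p^2$.

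\begin{lemma}\label{large}
There are $O_\epsilon(T^{2/3+\epsilon})$ integers $|t|\le T$ that are special at some prime $p>Z$. Each of them has $\#\Sel_2(E_t)\ll T^{3/10}$.
\end{lemma}

\begin{proof}
The primes $p\in(P,2P]$ account for $O(T/P+P)$ values of $t$. This suffices for $Z\le P\le T^{2/3}$, as $Z=T^{7/15}$. If $p>T^{2/3}$, write $D(t)=kp^2$ with $0<|k|\ll T^{2/3}$. For each $k$, the equation $kp^2-27t^2=4A^3$ has $O(T^\epsilon)$ solutions, by \eqref{conic}.

Let $K=\Q[x]/(g_t)$. The usual $2$-descent embeds $\Sel_2(E_t)$ in the group of classes in $K^\times/K^{\times2}$ that have even valuation at all primes not dividing $2D(t)$. Hence
\begin{equation}\label{descent}
\#\Sel_2(E_t)\ll_\epsilon T^\epsilon\,\#{\rm Cl}(K)[2].
\end{equation}
If $g_t$ is reducible, this is $O(T^\epsilon)$ by genus theory. For cubic fields, \cite[Theorem 1.1]{BSTTTZ} gives $\#{\rm Cl}(K)[2]\ll|{\rm Disc}\,K|^{0.28}$. Since $\Z[x]/(g_t)$ is not maximal at $p$, we have $|{\rm Disc}\,K|\le|D(t)|/p^2\ll T^{16/15}$. Finally, $0.28\cdot16/15<3/10$.
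\end{proof}

\begin{proof}[Proof of Theorem \ref{tail}]
By Lemma \ref{large}, the primes $p>Z$ contribute $O(T^{29/30+\epsilon})$, which is admissible. There are $O(T/Y+Z)$ values of $t$ that are special at some $p\in(Y,Z]$. For each of them, choose one such $p$. As $\#E_t(\Q_p)/2E_t(\Q_p)\le4$, we have
\[
\#\Sel_2(E_t)\le4\,\#\Sel_{\{p\}}(E_t).
\]
The form $f_t$ is weak at $p$, because $f_t(4x,1)=64g_t(x)$.

Let $f$ be an integral form representing a nonzero element of $\Sel_{\{p\}}(E_t)$. It is rootless and $G(\Q_p)$-equivalent to $f_t$. Since $G(\Q_p)=G(\Z_p)G(\Z[1/p])$, some $\gamma\in G(\Z[1/p])$ carries $f$ into the $G(\Z_p)$-orbit of $f_t$. Then $\gamma f$ is integral, is weak at $p$, and represents the same Selmer element. Distinct elements give distinct $\Gamma$-orbits. So the sum of $\#\Sel_{\{p\}}(E_t)-1$ over our $t$ is at most the number of orbits in Corollary \ref{weak}.
\end{proof}

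\subsection{Proof of Theorem \ref{general}}
For $f\in V_{\Z_p}$ with $\Delta(f)\ne0$, put
\[
m_p(f)=\#\{\gamma\in G(\Z_p)\backslash G(\Q_p):\gamma f\in V_{\Z_p}\}.
\]
For integral $f$, \cite[Proposition 3.6]{BS} states that
\begin{equation}\label{mass}
\prod_pm_p(f)=\sum_{f'}\frac{\#\Aut_\Q(f)}{\#\Aut_\Z(f')},
\end{equation}
where $f'$ runs over the $\Gamma$-orbits of integral forms in $G(\Q)f$.

\begin{lemma}\label{local}
There is an absolute constant $p_0\geq5$ such that the following hold for all $p\ge p_0$ and all $f\in V_{\Z_p}$ with $\Delta(f)\neq0$.
\begin{itemize}
\item[\textnormal{(a)}] If $f$ is not weak at $p$, then $m_p(f)=1$. If $p^5\nmid\Delta(f)$, then $m_p(f)\le7$.
\item[\textnormal{(b)}] If $\beta_p(f)=0$, then $f$ is soluble over $\Q_p$.
\item[\textnormal{(c)}] If $f$ belongs to $t$ and $\beta_p(f)=1$, then $t$ is special at $p$.
\end{itemize}
\end{lemma}

\begin{proof}
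(a) The cosets $\gamma$ are the vertices of the tree of $G(\Q_p)$. Consider a vertex at distance $j$ from the origin. In suitable coordinates, it gives an integral form exactly when $p^{2j}\mid a$ and $p^j\mid b$. So these vertices form a subtree, whose edges at a given form correspond to the points $r$ at which that form is weak. This proves the first claim.

The same conditions imply $p^{2j}\mid\Delta$. If $p^5\nmid\Delta$, then $j\le2$, and no form in the subtree is divisible by $p$. Each of these forms has at most two multiple roots modulo $p$, so $m_p(f)\le1+2+4$.

(b) The reduction of $f$ is not a constant times a square. For large $p$, the Weil bound shows that it takes a nonzero square value. Apply Hensel's lemma.

(c) Put
\[
R(x)=\frac12\det\begin{pmatrix}2a&b&x\\b&2(c-x)&d\\x&d&2e\end{pmatrix}=x^3-cx^2+(bd-4ae)x+4ace-ad^2-b^2e.
\]
Then $27R((z+c)/3)=z^3-3Iz+J=-1728\,g_t(-z/12)$. It suffices to find $x\in\Z_p$ with $p^2\mid R(x)$ and $p\mid R'(x)$. If $f$ is weak, we may assume $p^2\mid a$ and $p\mid b$, and then $x=0$ works. If $f\equiv w(q_0x^2+q_1xy+q_2y^2)^2\pmod p$, then the matrix at $x=2wq_0q_2$ is congruent to $(2wq_iq_j)$. It has rank at most $1$ modulo $p$, which gives both divisibilities.
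\end{proof}

Define $\phi_p(f)=1/m_p(f)$ if all of the following hold, and $\phi_p(f)=0$ otherwise:
\begin{itemize}
\item $\Delta(f)\neq0$, $I(f)\in48\Z_p$, and $J(f)\in-1728(t_0+m_0\Z_p)$;
\item $f$ is soluble over $\Q_p$;
\item if $p\in\Sigma$, then $f$ has a root in $\PP^1(\Q_p)$.
\end{itemize}
This function does not depend on $A$, and it is locally constant where $\Delta\ne0$. Put $\phi=\prod_p\phi_p$ and $\cJ=-1728\,\cI/T$. The parametrization and \eqref{mass} give
\[
N(\phi)=\sum_{\substack{t\in\cI\\t\equiv t_0\ (m_0)}}\frac{\#\Sel_\Sigma(E_t)-1}{\#E_t(\Q)[2]}.
\]
If $g_t$ is reducible, it has an integer root of size $O(\lambda)$, and this root determines $t$. By \eqref{descent}, dropping the denominators changes the sum by $O(\lambda^{1+\epsilon})$. So it suffices to evaluate $N(\phi)$.

Let $\eta$ be as in Theorem \ref{count}, and put
\[
Y=\lambda^{\eta/3},\qquad\delta=\eta/300.
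\]
Then $|\cI|\ge\lambda^{3-\eta/100}$. Hence $Y\lambda^{3-\eta}$ and $\lambda^{3+\epsilon}Y^{-1/32}$ are both $o(|\cI|)$ for small $\epsilon$. Fix $M>\max(p_0,m_0)$ and $k\ge1$. Let $\psi_p=\phi_p1_{p^k\nmid\Delta}$ for $p\le M$, and $\psi_p=1$ for $p>M$. Then $\psi=\prod_p\psi_p$ is a weight whose modulus is independent of $T$ and $A$.

\begin{lemma}\label{compare}
We have $N(\phi)-N(\psi)\ll(M^{-1}+\varepsilon_{M,k}+o(1))|\cI|$ as $T\to\infty$. Here $\varepsilon_{M,k}$ is independent of $A$ and $\cI$, and tends to $0$ as $k\to\infty$ with $M$ fixed.
\end{lemma}

\begin{proof}
Both functions take values in $[0,1]$, so it suffices to count the $\R$-soluble orbits in $\cX$ with $J\in\lambda^3\cJ$ on which they differ. Each such orbit is of one of four kinds.

\emph{(i) $p^k\mid\Delta(f)$ for some $p\le M$.} By Theorem \ref{count} and Lemma \ref{density}(b), there are $\ll(\varepsilon_{M,k}+o(1))|\cI|$ of these.

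\emph{(ii) $\phi_p(f)\ne1$ for some $p\in(M,Y]$.} Then $\beta_p(f)=1$, by Lemma \ref{local}. By Theorem \ref{count} and Lemma \ref{density}(a), there are $\ll|\cI|/M+Y\lambda^{3-\eta}$ of these.

\emph{(iii) $f$ is weak at some $p\in(Y,Z]$.} By Corollary \ref{weak}, there are $o(|\cI|)$ of these.

\emph{(iv) None of the above holds.} Then $\psi(f)\ne0$, so $f$ belongs to an integer $t$. Also $\phi_p(f)\ne1$ for some $p>Y$, so $t$ is special at $p$, by Lemma \ref{local}.

We claim that $\prod_pm_p(f)\ll_{M,k}1$ in case (iv). For $p\le M$, the function $m_p$ is bounded on the compact set where $p^k\nmid\Delta$. For $M<p\le Z$, we have $m_p(f)=1$. Since $0<|\Delta(f)|\ll\lambda^6$ and $Z=\lambda^{7/5}$, at most two primes $p>Z$ have $p^2\mid\Delta(f)$, and none has $p^5\mid\Delta(f)$. Lemma \ref{local}(a) now proves the claim. By \eqref{mass}, each $G(\Q)$-orbit contains $O_{M,k}(1)$ orbits of kind (iv).

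An integral form belonging to $t$ is soluble at every $p\ge p_0$ not dividing $D(t)$. So its class lies in the group obtained from $\Sel_2(E_t)$ by dropping the local conditions at the remaining places. The local groups $H^1(\Q_v,E_t[2])$ have bounded order, so this group has order $\ll T^\epsilon\#\Sel_2(E_t)$. By Theorem \ref{tail}, there are $o(|\cI|)$ orbits of kind (iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
It remains to evaluate $N(\psi)$. We use the local mass formula of \cite[Corollary 3.8; see also Proposition 3.9]{BS}. Let $h$ be a continuous $G(\Q_p)$-invariant function on $V_{\Z_p}$, supported on soluble forms with $\Delta\ne0$, $48\mid I$ and $1728\mid J$. The formula states that
\[
\int_{V_{\Z_p}}\frac{h(f)}{m_p(f)}\,df=\Big|\frac1{27}\Big|_p(1-p^{-2})\iint\sum_f\frac{h(f)}{\#\Aut_{\Q_p}(f)}\,dI\,dJ,
\]
where $f$ runs over the soluble $G(\Q_p)$-orbits with invariants $(I,J)$.

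Apply it with $h/m_p$ equal to $\psi_p$ times a test function of $I$ supported near $n$. For $p\notin\Sigma$, the orbits that we count have total mass
\[
c_p=\frac{\#E_t(\Q_p)/2E_t(\Q_p)}{\#E_t(\Q_p)[2]}=|2|_p^{-1}.
\]
For $p\in\Sigma$, only the zero class is counted, and the mass is $c_p=1/\#E_{t_0}(\F_p)[2]$. Substituting $J=-1728t$, we obtain for $p\le M$
\[
\sigma_p(\psi_p;n)=|64|_p\,(1-p^{-2})\,c_p\,\nu_{p,k},
\]
where $\nu_{p,k}$ is the measure of the set of $t\in t_0+m_0\Z_p$ with $p^k\nmid2^{12}D(t)$. Since $D(t)$ is quadratic with leading coefficient $27$, we have $\nu_{p,k}\to|m_0|_p$ as $k\to\infty$, uniformly in $A$.

By Proposition \ref{circle}, the primes $p>M$ contribute a factor $1+O(M^{-1/2})$. As $\lambda^3|\cJ|=1728|\cI|$, Theorem \ref{count} gives
\[
\frac{N(\psi)}{|\cI|}=\big(1+O(M^{-1/2})\big)\,2\zeta(2)\prod_{p\le M}(1-p^{-2})\nu_{p,k}\prod_{p\in\Sigma}c_p+o(1).
\]
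Combine this with Lemma \ref{compare}. Let $T\to\infty$, then $k\to\infty$, and then $M\to\infty$. This proves Theorem \ref{general}. The case $m_0=1$, $\Sigma=\emptyset$ gives Theorems \ref{main} and \ref{uniform}.
\end{proof}

\subsection{Fibers of small Selmer rank}
In this subsection $A$ is fixed. Let $\mathcal S$ be a finite set of primes containing $2$ and $3$. Call $t$ \emph{good} if $g_t$ is irreducible, $D(t)>0$, and $\ell^2\nmid D(t)$ for every prime $\ell\notin\mathcal S$. At each such $\ell$, the curve $E_t$ then has either good reduction, or multiplicative reduction with discriminant of valuation $1$.

\begin{lemma}\label{good}
Every residue class whose modulus is composed of primes in $\mathcal S$ contains a residue class in which the good $t$ have relative lower density at least $9/10$.
\end{lemma}

\begin{proof}
Take $M$ larger than $|A|$ and than the primes in $\mathcal S$. For each prime $\ell\le M$ outside $\mathcal S$, fix a class modulo $\ell$ on which $\ell\nmid D(t)$. In the resulting progression, the primes $\ell\in(M,Z]$ exclude a proportion $O(1/M)+o(1)$ of the $|t|\le T$. The primes $\ell>Z$ exclude a proportion $o(1)$, by Lemma \ref{large}. The other two conditions also exclude a proportion $o(1)$. Now take $M$ large.
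\end{proof}

\begin{proof}[Proof of Theorem \ref{small}(a)]
We use the following case of a result of Mazur and Rubin \cite[Proposition 3.3]{MR}. Suppose that at every prime $\ell\ge5$, the curve $E$ has good reduction or multiplicative reduction with discriminant of odd valuation. Let $d\equiv1\pmod{24}$ be a positive squarefree product of primes of good reduction. If the map
\begin{equation}\label{loc}
\Sel_2(E)\longrightarrow\bigoplus_{\ell\mid d}E(\Q_\ell)/2E(\Q_\ell)
\end{equation}
is an isomorphism, then the quadratic twist of $E$ by $d$ has trivial $2$-Selmer group.

Since $p,q\nmid6A$, there is a class modulo $pq$ on which $-D(t)$ is a quadratic nonresidue modulo both primes. On this class $g_t$ has exactly one root modulo each of them, so both local groups in \eqref{loc} have order $2$. Apply Lemma \ref{good} with $\mathcal S=\{2,3,p,q\}$. Then apply Theorem \ref{general} to the resulting progression, with $\Sigma=\{p,q\}$. The average of $\#\Sel_\Sigma(E_t)-1$ is $1/2$. So a proportion at least $2/5-o(1)$ of the $t$ in the progression are good and have $\Sel_\Sigma(E_t)=0$.

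For these $t$, the group $\Sel_2(E_t)$ embeds in $\F_2\oplus\F_2$. It projects isomorphically onto some subset of the two coordinates, so \eqref{loc} is an isomorphism for some $d\mid pq$. The twist of $E_t$ by $d$ is $E_{d^2A,d^3t}$. Therefore
\[
\sum_{d\mid pq}\#\{|t|\le T:\Sel_2(E_{d^2A,t})=0\}\gg T
\]
for all large $T$, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}(b)]
The curve $E_{-t}$ is the twist of $E_t$ by $-1$. As in \cite{BS3}, we arrange that this twist changes the root number $w$.

Let $D'(t)$ be $D(t)$ with its factors $2$ and $3$ removed. Local root numbers are locally constant in the coefficients \cite{He}. So we may fix a class modulo a power of $6$ on which $D'(t)$ is constant modulo $4$, and on which the local root numbers of $E_{\pm t}$ at $2$ and $3$ are constant.

Since $3A$ is not a square, there is a prime $\ell\equiv3\pmod4$, not dividing $6A$, modulo which $-3A$ is a square. Each of the conditions $\ell\nmid D(t)$ and $\ell^2\,\|\,D(t)$ can then be imposed by a congruence modulo $\ell^3$. Take $\mathcal S=\{2,3,\ell\}$. For good $t$, the reduction is multiplicative at every $p\mid D'(t)$. Twisting by $-1$ interchanges split and nonsplit reduction exactly when $p\equiv3\pmod4$. Hence, for a constant sign $\varepsilon$,
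\[
w(E_t)w(E_{-t})=\varepsilon\prod_{p\mid D'(t)}\Big(\frac{-1}p\Big)=\pm\,\varepsilon\Big(\frac{-1}{D'(t)}\Big).
\]
The sign is $+$ under the first condition at $\ell$ and $-$ under the second. Choose the condition that makes the product $-1$, and apply Lemma \ref{good}.

By Monsky's $2$-parity theorem \cite{Mo}, $w(E)=(-1)^{\dim\Sel_2(E)}$ whenever $E(\Q)[2]=0$. So for good $t$ in our progression, one of $\Sel_2(E_t)$ and $\Sel_2(E_{-t})$ has odd dimension. Unless it has order $2$, we have
\[
\#\Sel_2(E_t)+\#\Sel_2(E_{-t})\ge9.
\]
By Theorem \ref{general}, the left side has average $6$ on the progression. Thus the inequality holds for a proportion at most $2/3+o(1)$. For a proportion at least $9/10-2/3-o(1)$, the parameter $t$ is good and one of $E_{\pm t}$ has a $2$-Selmer group of order $2$.
\end{proof}

\end{document}
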